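\documentclass{article}
\title{Very smooth shifted primes and consecutive integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ef}{\mathsf{E}}
\newcommand{\Df}{\mathsf{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\numberwithin{equation}{section}

\begin{document}
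\maketitle

\begin{abstract}
Let $\ell$ be a nonzero integer. We prove that, for an absolute constant $c>0$, there are infinitely many primes $p$ such that $p+\ell$ has no prime factor above $\exp((\log p)^{1-c})$, and infinitely many $n$ such that $n(n+\ell)$ has no prime factor above $\exp((\log n)^{1-c})$. In both problems we find at least $xu^{-Cu}$ solutions up to $x$, where $u=(\log x)^c$. This is optimal apart from the value of $C$. Earlier work reached $p^{\varepsilon}$ for the first problem and $n^{O(\log\log\log n/\log\log n)}$ for the second. The main tool is a short comparison of a divisibility graph with its Kubilius model, whose error is smaller than every power of $1/\log x$.
\end{abstract}

\section{Introduction and history}
Let $P^+(n)$ be the largest prime factor of $n$. We call $n$ \emph{$y$-smooth} if $P^+(n)\le y$, and write $u=\log x/\log y$. If $u\to\infty$ and $y\ge(\log x)^2$, the number of $y$-smooth integers up to $x$ is \cite[Ch.~III.5]{Ten}
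\begin{equation}\label{eq:psi}
\Psi(x,y)=xu^{-(1+o(1))u}.
\end{equation}
Fix an integer $\ell\neq0$. We study
\[
\pi_\ell(x,y):=\#\{|\ell|<p\le x: P^+(p+\ell)\le y\},\qquad
\Psi_\ell(x,y):=\#\{|\ell|<n\le x: P^+(n(n+\ell))\le y\}.
\]

\subsection{The Kubilius model for shifted primes}
The Kubilius model replaces the exponents of the primes up to $y$ in a random integer by independent random variables. For $p+\ell$, with $p$ a random prime up to $x$, Ford \cite{Ford} proved that the error in total variation is $O(u^{-\theta u}+(\log x)^{-A})$ for any $\theta<1/2$ and $A>0$. Gorodetsky \cite{Gor} extended this to all sequences with a positive level of distribution.

These theorems describe the $y$-smooth part of $p+\ell$ while it stays below the level of distribution. The far end of its distribution, where the smooth part is all of $p+\ell$, is what $\pi_\ell(x,y)$ counts. There the error term exceeds the expected probability, and no lower bound follows.

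\subsection{Erd\H{o}s' problem on shifted primes}
Lower bounds for $\pi_\ell(x,y)$ go back to the work of Erd\H{o}s \cite{Erd35} on popular values of Euler's function; see also \cite{Pom}. For a long time the issue was the exponent in $y=x^{\delta}$. Baker and Harman \cite{BH} reached $\delta=0.2961$, and Lichtman \cite{Lic} reached $\delta=0.2844$. In 2026 OpenAI \cite{OAI1} proved that $\pi_{-1}(x,x^\delta)\ge x^{1-o(1)}$ for every fixed $\delta>0$, and deduced that infinitely many $n$ have more than $n^{1-\varepsilon}$ preimages under Euler's function. A companion paper \cite{OAI2} gives the Poisson--Dirichlet law for $p-1$. These results concern bounded $u$.

\subsection{Consecutive integers}
Erd\H{o}s \cite{Erd76} expected that $P^+(n(n+1))<(\log n)^{2+\varepsilon}$ infinitely often. Hildebrand \cite{Hil} proved $\Psi_1(x,x^\delta)\gg_\delta x$. Balog, Erd\H{o}s and Tenenbaum \cite{BET} found smooth pairs with $u$ as large as
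\begin{equation}\label{eq:old}
u\asymp \frac{\log\log x}{\log\log\log x},
\end{equation}
and we know of no later improvement of this range. Asymptotic formulas for $\Psi_1$ are now available, at almost all scales by Tao and Ter\"av\"ainen \cite{TT}, and at all scales for fixed $u$ by OpenAI \cite{OAI3}. By \eqref{eq:psi}, however, an error term of relative size $(\log x)^{-A}$ can never take us past \eqref{eq:old}.

\subsection{Divisibility graphs}
The recent progress rests on graphs that join $N$ to $N+kd$ when $d\mid N$. They appear in Tao's work \cite{Tao} on Chowla's conjecture. Helfgott and Radziwi{\l}{\l} \cite{HR} bounded their eigenvalues by the trace method, and Pilatte \cite{Pil} obtained a saving of a power of $\log x$. The weighted graphs of \cite{OAI1} save any fixed power of $\log x$; see also Walsh \cite{Wal}. To pass \eqref{eq:old} one needs a saving beyond all such powers.

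\subsection*{Conventions}
We write $e(t)=e^{2\pi it}$, and $n\sim N$ for $N<n\le2N$. Dirichlet convolution is $*$ and Euler's function is $\varphi$. Implied constants may depend on $\ell$ and on the constant $c$ below. Throughout, $x$ is sufficiently large.

\section{Main result}
We obtain a saving of the shape $\exp(-(\log x)^{c})$ in a shifted correlation sum. We begin with its applications, in which $u$ is a power of $\log x$.

\begin{thm}\label{thm:primes}
Fix $\ell\ne0$ and $0<c\le10^{-3}$. Put $u=(\log x)^c$ and $y=x^{1/u}=\exp((\log x)^{1-c})$. There is a constant $C$ such that, for all large $x$,
\[
\pi_\ell(x,y)\ge xu^{-Cu}.
\]
\end{thm}

\begin{thm}\label{thm:pairs}
With the same notation, $\Psi_\ell(x,y)\ge xu^{-Cu}$ for all large $x$.
\end{thm}

By \eqref{eq:psi}, neither bound can hold with $C<1$. So $\log(x/\pi_\ell(x,y))$ and $\log(x/\Psi_\ell(x,y))$ both have order $u\log u$. For each $c<10^{-3}$ we get infinitely many $p$ with $P^+(p+\ell)\le\exp((\log p)^{1-c})$, and infinitely many $n$ with $P^+(n(n+\ell))\le\exp((\log n)^{1-c})$. We have not optimized the constant $10^{-3}$. The bound $(\log n)^{2+\varepsilon}$ expected by Erd\H{o}s remains open.

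\begin{cor}\label{cor:totient}
For infinitely many $n$, the equation $\varphi(m)=n$ has at least $n^{1-(\log\log n)^{-1/1000}}$ solutions.
\end{cor}

To state the full result we fix parameters for the rest of the paper. Let $\LL=\log x$ and $u=\LL^c$. Let $J=J(x)$ be an integer with $J/u\to\infty$ and $J\le u\log u$. Put
\[
Z=J^J,\qquad B=J^{40},\qquad W=\exp(B^2),\qquad P=2\exp(2^i),\qquad z=P^{3/2},
\]
where $i$ is the integer with $B^3\le2^i<2B^3$. We shall constantly use
\begin{equation}\label{eq:sizes}
\LL^{O(u)}e^{O(J)}=Z^{o(1)},\qquad B^{O(B)}=W^{o(1)},\qquad W=P^{o(1)},\qquad B^{20}\le\LL.
\end{equation}
Let $\Pa$ be the set of primes in $(P,z]$ and let $Q$ be their product. Put $\lambda=\sum_{p\in\Pa}1/p=\log\frac32+o(1)$ and $\sigma_j=\lambda^j/j!$, so that $\sigma_J=Z^{-1+o(1)}$. A \emph{random prime} takes the value $p\in\Pa$ with probability $1/(\lambda p)$. Let $\pi_j(a)$ be the probability that the product of $j$ independent random primes is $a$. Then $\pi_j(a)\le1/(\sigma_ja)$, with equality when $a$ is a product of $j$ distinct primes of $\Pa$.

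We call an arithmetic function $\alpha$ \emph{$U$-uniform} if
\[
\bigg|\sum_{n\in I,\ n\equiv r\bmod q}\alpha(n)n^{-1-i\tau}\bigg|\le\frac1U
\]
for all intervals $I$, all residue classes with $q\le U$, and all $|\tau|\le x^3$.

\begin{thm}\label{thm:main}
Consider the following data:
\begin{itemize}
\item a number $X\in[x^{1/2},x^2]$ and an integer $k$ with $0<|k|\le W$;
\item functions $f_1,f_2,g$ supported on positive integers coprime to $Q$, such that $|f_1|*|f_2|$ and $|g|$ are at most $1$ and vanish outside $[1,X]$.
\end{itemize}
Suppose that $f_1$ is $W^{20}$-uniform, that $|f_2|\le1$, and that $f_2$ vanishes below $x^{1/20}$. Then $f=f_1*f_2$ satisfies
\begin{equation}\label{eq:main}
\bigg|\sum_{a,b}\pi_J(a)\pi_J(b)\sqrt{ab}\sum_{bw-av=k}f(v)g(w)\bigg|\le XZ^{-18}.
\end{equation}
\end{thm}

The trivial bound is $2X$. The integers $av$ lie in a set of density about $1/Z$, and it is essential for the application to primes that we save a large power of this density.

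\subsection{Remark on the proof of Theorem \ref{thm:main}}
The architecture is that of \cite{OAI1}. From there we take the graph on integers with many prime factors in a given range, its comparison with an operator on independent primes, the use of permutation symmetry and signed comparison terms to bound that operator, and the determinant identity in the Type II estimate. The short interval estimate in \S\ref{sec:short} follows Matom\"aki and Radziwi{\l}{\l} \cite{MR}. We use no theorem of \cite{OAI1}.

In \cite{OAI1} the lists of primes have fixed length in each of about $\log\log x$ ranges, and the comparison requires a long analysis of closed walks in which primes recur. We use a single range, and vertices having \emph{exactly} $m$ prime factors in it, where $m$ is a power of $\log x$. The new step is Proposition \ref{prop:transfer}. It bounds the cost of making the divisibility conditions independent by the \emph{total influence} of the test functions, using one application of the Cauchy--Schwarz inequality. The functions that arise in the trace method have total influence at most $\LL$ times their squared norm, and the degree of the graph is far larger than this. So no walks have to be classified, and the parameters are free to grow.

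\section{Analytic facts}\label{sec:facts}
We call $n$ \emph{rough} if it has no prime factor $\le z$, and let $\rho$ be the indicator of the rough integers. Put $\VV=\prod_{p\le z}(1-1/p)$. Let $\Lambda_0(n)$ be $\log n$ if $n$ is prime, and $0$ otherwise.

The Vinogradov--Korobov theorem \cite[Ch.~9]{Mon} says that, for $\chi$ modulo $q$ and $|\Im s|\le T$ with $T\ge10$, the function $L(s,\chi)$ has no zero with
\[
\Re s\ge1-c_1/\big(\log q+(\log T)^{2/3}(\log\log T)^{1/3}\big),
\]
except possibly one real zero. That exception is now known not to occur: real zeros $\beta$ satisfy $(1-\beta)\log q\gg1$ \cite{OAI4,Guo}.

\begin{lem}\label{lem:pnt}
Let $\chi$ be a character modulo $q\le W^{30}$, let $|\tau|\le x^3$, and let $I\subseteq[\exp(\LL^{0.99}),x]$ be an interval. For $(\gamma,c_\gamma)=(\Lambda_0,1)$, $(\rho/\VV,1)$ and $(\mu\rho,0)$ we have
\[
\sum_{n\in I}\gamma(n)\chi(n)n^{-1-i\tau}=c_\gamma\one_{\chi=\chi_0}\int_It^{-1-i\tau}\,dt+O(e^{-\LL^{1/5}}).
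\]
Moreover, for $U=x^{1/9}$,
\begin{equation}\label{eq:musums}
\sum_{d\le U}\frac{\mu(d)\rho(d)}d\ll e^{-\LL^{1/5}},\qquad
\sum_{d\le U}\frac{\mu(d)\rho(d)}d\log\frac Ud=\frac1\VV+O(e^{-\LL^{1/5}}).
\end{equation}
\end{lem}
\begin{proof}
There are no zeros in $\Re s\ge1-\LL^{-7/10}$, $|\Im s|\le x^6$, and $\log|L(s,\chi)|\le O(\LL)$ there. (For $\chi=\chi_0$, work with $L(s,\chi)(s-1)/s$.) We also have $\log L(s,\chi)\ll\log\LL$ for $\Re s\ge1+\LL^{-3/4}$. The Borel--Carath\'eodory and three circles theorems extend the last bound to $\Re s\ge1-2\LL^{-3/4}$, $|\Im s|\le x^5$. In this region $\prod_{p\le z}(1-\chi(p)p^{-s})^{\pm1}\ll\LL^{O(1)}$. Now apply Perron's formula with height $x^4$, and move the contour to the line on which the argument of $L$ has real part $1-\LL^{-3/4}$. All the integrands are $\LL^{O(1)}$ times the Perron kernel there, and the residues give the main terms.
\end{proof}

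\begin{rem}\label{rem:siegel}
The infinitude of solutions does not depend on \cite{OAI4,Guo}. We only need $x$ to be \emph{regular}, meaning that no $L(s,\chi)$ of modulus at most $\exp(\LL^{1/2})$ has a real zero $\beta>1-\LL^{-2/3}$. If a large $x$ has such a zero, define $x'>x$ by $\beta=1-(\log x')^{-2/3}$. By Page's theorem \cite[Ch.~14]{Dav}, $x'$ is regular. So classical results alone give Theorems \ref{thm:primes} and \ref{thm:pairs} for an unbounded set of $x$, and give Corollary \ref{cor:totient}.
\end{rem}

We also need the following standard estimates. In (b) and (c), $\mathcal T\subseteq[-x^3,x^3]$ is $1$-separated.
\begin{enumerate}
\item[(a)] If $c_n$ is supported on $[Y,16Y]$ and $1\le H\le Y/10$, then
\[
\int_\RR\bigg|\frac1H\sum_{t<n\le t+H}c_n\bigg|^2dt\ll Y\int_\RR\bigg|\sum_nc_nn^{-1-i\tau}\bigg|^2\min\Big\{1,\frac{Y}{H|\tau|}\Big\}^2d\tau
\]
(see the proof of \cite[Lem.~14]{MR}). Also $\int_{-T}^T|\sum_{n\le N}c_nn^{-i\tau}|^2d\tau\ll(T+N)\sum|c_n|^2$.
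\item[(b)] If $P/2\le P_1\le z$, $|c_p|\le1$, and $|\sum_{p\sim P_1}c_pp^{-1-i\tau}|\ge W^{-21}$ on $\mathcal T$, then $|\mathcal T|\le x^{o(1)}$. This is \cite[Lem.~8]{MR} together with \eqref{eq:sizes}.
\item[(c)] If $N\ge x^{1/21}$, $|c_n|\le1$ and $|\mathcal T|\le x^{o(1)}$, then $\sum_{\tau\in\mathcal T}|\sum_{n\sim N}c_nn^{-1-i\tau}|^2\ll\LL$. This follows by duality from van der Corput's bound $\sum_{n\sim N}n^{i\tau}\ll N/(1+|\tau|)+N^{1-\delta}$, valid for $|\tau|\le N^{70}$ with an absolute $\delta>0$ \cite[Chs.~8, 9]{IK}.
\item[(d)] If $|\gamma-r/q|\le q^{-2}$ and $(r,q)=1$, then \cite[Ch.~25]{Dav}
\[
\sum_{m\sim M,\,n\sim N}\alpha_m\beta_ne(\gamma mn)\ll\|\alpha\|_2\|\beta\|_2\,(MN/q+M+N+q)^{1/2}\log(2qMN).
\]
\item[(e)] For $\alpha,\beta$ supported on $[1,M]$ and $[1,N]$, the large sieve gives \cite[Ch.~28]{Dav}
\[
\sum_{q\le R}\frac q{\varphi(q)}\sum_{\chi\text{ prim.}}\max_I\bigg|\sum_{mn\in I}\alpha_m\beta_n\chi(mn)\bigg|\ll(M+R^2)^{1/2}(N+R^2)^{1/2}\|\alpha\|_2\|\beta\|_2\log(2MN).
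\]
\item[(f)] Put $g_\ell(d)=\one_{(d,2\ell)=1}/\varphi(d)$ and $\VV_\ell=\prod_{p\le z}(1-g_\ell(p))\asymp\VV$. If $a_n\ge0$ and $\sum_{\delta\mid n}a_n=g_\ell(\delta)\mathcal X+r_\delta$, the fundamental lemma of the sieve \cite[\S3]{Gor} gives
\[
\sum_na_n\rho(n)=\mathcal X\VV_\ell(1+O(Z^{-2}))+O\bigg(\sum_{\delta\le x^{1/12},\ P^+(\delta)\le z}|r_\delta|\bigg).
\]
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
In this section $m=5B$ and $L=z^{10B}$, so that $\log L\ll B^4$. Let $\Aa_j$ be the set of products of $j$ distinct primes of $\Pa$. For $j\le m$ we have
\[
\sum_{a\in\Aa_j}\frac1a\le\sigma_j\le1,\qquad \sigma_j^{-1}=W^{o(1)},\qquad \binom mj\sigma_m=\sigma_j\sigma_{m-j}.
\]
Bold letters denote tuples of primes of $\Pa$, and the corresponding plain letters denote their products. Under an expectation, the entries are independent random primes.

\subsection{The graph}
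Call $A\in\Aa_m$ \emph{good} if, for each $q\in\Pa$ not dividing $A$, no residue class modulo $q$ contains more than $4^J$ of the divisors $a\in\Aa_J$ of $A$.

\begin{lem}\label{lem:good}
A product of $m$ independent random primes is good with probability $1-O(P^{-1/3})$.
\end{lem}
\begin{proof}
Two of the primes coincide with probability $O(m^2/P)$. Suppose that they are distinct and that the condition fails for $q$. Among more than $4^J$ index sets of size $J$ with congruent products, we can find $S_0\ne S_1$ and $S_2\not\subseteq S_0\cup S_1$. Take $i_1\in S_1\setminus S_0$ and $i_2\in S_2\setminus(S_0\cup S_1)$. Given the other primes, the two congruences determine first $p_{i_1}$ and then $p_{i_2}$ modulo $q$. A random prime lies in a given class modulo $q$ with probability $O(P^{-1}\log P)$. The union bound gives $O(zm^{3J}P^{-2}\log^2P)$.
\end{proof}

A \emph{kernel of order $j$} is a function $K(\ba,\bb,h)$ on $\Pa^j\times\Pa^j\times\ZZ$. For $a,b\in\Aa_j$, let $K(a,b,h)$ be its average over the orderings of the prime factors of $a$ and of $b$. Define a matrix indexed by $\ZZ$ as follows. Put
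\[
T_K(N,N')=\frac{K(a,b,h)}{\binom mj\sigma_j}
\]
if $(N,Q)=da$ and $(N',Q)=db$ are good, $a,b\in\Aa_j$ are coprime, and $N'=N+dh$. Put $T_K(N,N')=0$ otherwise.

The kernel that encodes \eqref{eq:main} is $K_0=\one_{h=k}$, of order $J$. We compare it with kernels in which $h$ is spread over a long interval. Define $c_s$ by
\[
(1-(1-t)^B)^2=\sum_{s=2}^{2B}c_st^s,\qquad\text{so that}\qquad\sum_s|c_s|\le4^B.
\]
Let $2\le s,s'\le2B$ and $j=J+s+s'$. Let $a'$ be the product of the first $s$ entries of $\ba$, and $b'$ the product of the first $s'$ entries of $\bb$. Let $H_1,H_2\ge P^2/2$ run over the powers of $2$ for which $a'\sim H_1$ and $b'\sim H_2$ can occur. Put $H=H_1H_2$ and $H_0=\lfloor H/W^2\rfloor$. Let $\mathcal F\subset\RR/\ZZ$ be the set of fractions with denominator at most $W^2$, and put
\[
\varpi(n)=\frac1{H_0}\Big(1-\frac{|n|}{H_0}\Big)_+\sum_{\beta\in\mathcal F}e(-\beta n),\qquad
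\widehat\varpi(\alpha)=\sum_n\varpi(n)e(\alpha n)=\sum_{\beta\in\mathcal F}\Phi(\alpha-\beta),
\]
where $\Phi(\gamma)=(\sin(\pi H_0\gamma)/(H_0\sin\pi\gamma))^2$. The points of $\mathcal F$ are $W^{-4}$-separated and $|\mathcal F|\le W^4$. Hence $0\le\widehat\varpi\le2$, and $\widehat\varpi(\alpha)=1+O(W^{-2})$ when $\alpha$ is within $W/H$ of $\mathcal F$.

The \emph{comparison kernels} are the kernels of order $j$ given by
\[
K(\ba,\bb,h)=\one_{a'\sim H_1}\one_{b'\sim H_2}\,\varpi(h-ka'b').
\]
They satisfy
\begin{equation}\label{eq:spread}
|K(\ba,\bb,h)|\le 2W^6H^{-1}\one_{|h|\le5WH}.
\end{equation}
Write $c_K=c_sc_{s'}$, and let $\sum_K$ run over all choices of $(s,s',H_1,H_2)$. Then $\sum_K|c_K|=W^{o(1)}$. Our operator is
\[
T=T_{K_0}-\sum_Kc_KT_K.
\]
The entry $T(N,N')$ depends only on $(N,Q)$, $(N',Q)$ and $N'-N$, and it vanishes when $|N'-N|>L$. The absolute row and column sums of $T$ are at most $W^9$, since $N$, $a$ and $h$ determine $N'$.

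\subsection{The independent model}
For symmetric functions $\phi,\psi$ on $\Pa^m$, a real $\theta$, and a kernel $K$ of order $j$, put
\[
\mathcal M_K(\phi,\psi;\theta)=\EE\,\phi(\bd,\ba)\psi(\bd,\bb)\sum_hK(\ba,\bb,h)e(\theta dh),\qquad\bd\in\Pa^{m-j}.
\]
Norms of $\phi$ and $\psi$ are $L^2$ norms for the law of $m$ independent random primes.

\begin{lem}\label{lem:ideal}
Uniformly in $\theta$, we have $|\mathcal M_{K_0}-\sum_Kc_K\mathcal M_K|\le5Z^{-39/2}\|\phi\|\|\psi\|$.
\end{lem}
\begin{proof}
Let $\Ef_i$ average over the $i$th coordinate. For a set $S$ of coordinates put $\Ef_S=\prod_{i\in S}\Ef_i$ and $\Df_S=\prod_{i\in S}(1-\Ef_i)$. Choose disjoint sets $S_0,\dots,S_4$ with $|S_0|=J$ and $|S_1|=\dots=|S_4|=B$. Then
\[
\mathcal M_{K_0}=\EE\,(\Ef_{S_0}\phi)(\Ef_{S_0}\psi)\,e(\theta kd),
\]
where $d$ is the product of the coordinates outside $S_0$.

Fix $1\le i\le4$. As $S$ runs over the $J$-subsets of $S_0\cup S_i$, the projections $\Ef_S\Df_{(S_0\cup S_i)\setminus S}$ are mutually orthogonal. By symmetry, the images of $\phi$ under them have equal norms. Hence
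\[
\|\Df_{S_i}\Ef_{S_0}\phi\|^2\le\binom{B+J}J^{-1}\|\phi\|^2\le Z^{-39}\|\phi\|^2,
\]
and the same holds for $\psi$. At a cost of $4Z^{-39/2}\|\phi\|\|\psi\|$, we may therefore apply $(1-\Df_{S_1})(1-\Df_{S_2})$ to $\Ef_{S_0}\phi$ and $(1-\Df_{S_3})(1-\Df_{S_4})$ to $\Ef_{S_0}\psi$.

Expand these operators. In each term, $\phi$ is averaged over $s'$ further coordinates and $\psi$ over $s$ different ones. By symmetry the result is
\[
\sum_{s,s'}c_sc_{s'}\,\EE\,\phi(\bd,\ba)\psi(\bd,\bb)e(\theta kda'b'),\qquad\ba,\bb\in\Pa^{J+s+s'}.
\]
Split $a'$ and $b'$ dyadically. Each piece differs from the corresponding $\mathcal M_K$ by
\begin{equation}\label{eq:piece}
\EE_{\bd}\,(1-\widehat\varpi(\theta d))\sum_{a'\sim H_1,\ b'\sim H_2}\pi_s(a')\pi_{s'}(b')\phi_\bd(a')\psi_\bd(b')e(\theta kda'b').
\end{equation}
Here $\phi_\bd$ and $\psi_\bd$ are the averages of $\phi(\bd,\cdot)$ and $\psi(\bd,\cdot)$ over the remaining entries of $\ba$ and $\bb$.

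Fix $\bd$, and choose coprime $r,q$ with $q\le H/W$ and $|\theta kd-r/q|\le W/(qH)$. If $q\le W$, then $\theta d$ is within $W/H$ of $\mathcal F$, and so $1-\widehat\varpi(\theta d)\ll W^{-2}$. If $q>W$, then fact (d) and the bound $\pi_s(a')\le1/(\sigma_sa')$ show that the inner sum is at most $W^{-1/2+o(1)}\|\phi_\bd\|\|\psi_\bd\|$. By Cauchy--Schwarz in $\bd$, the quantity \eqref{eq:piece} is at most $W^{-1/2+o(1)}\|\phi\|\|\psi\|$. Summing over $K$ finishes the proof.
\end{proof}

\subsection{Removing the divisibility conditions}
Give $\ZZ/Q\ZZ=\prod_{q\in\Pa}\ZZ/q\ZZ$ the uniform probability measure. Let $\Df_q$ be the identity minus the average over the coordinate $N\bmod q$. Let $\mathcal H$ be the space of functions supported on those $N$ for which $(N,Q)$ is good. Every $F\in\mathcal H$ can be written uniquely as
\[
F(N)=\sum_{A\text{ good}}\one_{A\mid N}F_A(N),
\]
where $F_A$ does not depend on $N\bmod A$, and $F_A(N)=0$ if $N$ is divisible by a prime of $\Pa$ not dividing $A$. Put $F_A=0$ if $A$ is not good. Then $\|F\|^2=\sum_A\|F_A\|^2/A$. Define the \emph{total influence} of $F$ by
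\[
\mathcal I(F)=\sum_A\frac1A\sum_{q\in\Pa}\|\Df_qF_A\|^2.
\]
For $\theta\in\RR$ put $(T_\theta G)(N)=\sum_tT(N,N+t)e(\theta t)G(N+t)$. This is an operator on $\mathcal H$ of norm at most $W^9$.

\begin{proposition}\label{prop:transfer}
For $F,G\in\mathcal H$ and $\theta\in\RR$,
\[
|\EE_NF(N)(T_\theta G)(N)|\le Z^{-37/2+o(1)}\big(\|F\|\|G\|+\mathcal I(F)^{1/2}\|G\|+\|F\|\mathcal I(G)^{1/2}\big).
\]
\end{proposition}
\begin{proof}
Let $K$ be one of our kernels, of order $j$. Put $\kappa(h)=\sup|K(\cdot,\cdot,h)|$, $\kappa_1=\sum_h\kappa(h)$, and
\[
\Gamma=\max_{A,q,r}\ \sum_{a\mid A,\ a\in\Aa_j}\ \sum_h\kappa(h)\one_{hA/a\equiv r\bmod q},
\]
where $A$ is good and $q\in\Pa$ does not divide $A$. For $K_0$ we have $\kappa_1=1$ and $\Gamma\le4^J$. For a comparison kernel, \eqref{eq:spread} gives $\kappa_1\le W^8$ and $\Gamma\le\binom mjW^8/P$.

Write $\delta_a(N)=a\one_{a\mid N}$ and $N'=N+dh$. The contribution of $T_K$ to $\EE_NF\,T_\theta G$ is
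\begin{equation}\label{eq:form}
\frac1{\binom mj\sigma_j}\sum_{d,a,b,h}\frac{K(a,b,h)e(\theta dh)}{dab}\,\EE_N\,\delta_a(N)\delta_b(N')F_{da}(N)G_{db}(N'),
\end{equation}
where $d\in\Aa_{m-j}$ and $a,b\in\Aa_j$ are pairwise coprime. The condition $d\mid N$ has become the factor $1/d$, because nothing else depends on $N\bmod d$.

\emph{Removing $\delta_b$.} For $q\mid b$, let $b_{<q}$, $b_{\le q}$ and $b_{>q}$ be the products of the prime factors of $b$ in the indicated ranges. Then $\delta_b-1=\sum_{q\mid b}(\delta_q-1)\delta_{b_{<q}}$. In the term indexed by $q$, only $\delta_q(N')-1$ and $F_{da}(N)$ depend on $N\bmod q$. So replacing $\delta_b$ by $1$ changes the sum in \eqref{eq:form} by at most
\begin{equation}\label{eq:err}
\sum_{d,a,b,h}\frac{\kappa(h)}{dab}\sum_{q\mid b}\EE_N\,\delta_a(N)\delta_{b_{\le q}}(N')\,|\Df_qF_{da}(N)|\,|G_{db}(N')|.
\end{equation}
Consider the nonzero terms.
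\begin{enumerate}
\item[(i)] The number $a$ is determined by $(d,q,N)$. It is the product of the primes of $\Pa$ that divide $N$ but not $dq$.
\item[(ii)] The number $b_{\le q}$ is determined by $(d,q,N')$. It is the product of the primes of $\Pa$ up to $q$ that divide $N'$ but not $d$. In particular $q\mid N'$.
\end{enumerate}
Apply the Cauchy--Schwarz inequality over the nonzero terms. It bounds \eqref{eq:err} by $(\Sigma_F\Sigma_G)^{1/2}$, where the last two factors of \eqref{eq:err} are replaced by $|\Df_qF_{da}(N)|^2$ in $\Sigma_F$ and by $|G_{db}(N')|^2$ in $\Sigma_G$.

In $\Sigma_G$ we sum over $a$ first. By (i), the sum of $\delta_a(N)/a$ is at most $1$. Since $G_{db}$ does not depend on $N'\bmod b$, we get
\[
\Sigma_G\le j\kappa_1\sum_{d,b}\frac{\|G_{db}\|^2}{db}= j\kappa_1\binom mj\|G\|^2.
\]
In $\Sigma_F$ we sum over $b$ first. By (ii), and since $\sum_{n\in\Aa_i}1/n\le1$ for every $i$, the sum of $\delta_{b_{\le q}}(N')/b$ is at most $\one_{q\mid N'}$. Now $\delta_a(N)$ is the only factor that depends on $N\bmod a$, and it has mean $1$. Writing $A=da$, we get
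\[
\Sigma_F\le\sum_{A\text{ good}}\frac1A\sum_{q\nmid A}\EE_N|\Df_qF_A(N)|^2\sum_{a\mid A}\sum_h\kappa(h)\one_{q\mid N+hA/a}\le\Gamma\,\mathcal I(F).
\]

\emph{Removing $\delta_a$.} Repeat the argument with $(F,a,N)$ and $(G,b,N')$ interchanged. The factor $\delta_b$ is now absent, so in place of (i) we use $\sum_b1/b\le1$. The two steps together change \eqref{eq:form} by at most
\[
\frac1{\sigma_j}\bigg(\frac{j\kappa_1\Gamma}{\binom mj}\bigg)^{1/2}\big(\mathcal I(F)^{1/2}\|G\|+\|F\|\mathcal I(G)^{1/2}\big).
\]
For $K_0$ the factor in front is at most $Z^{-37/2+o(1)}$, because $\binom mJ\ge(m/J)^J\ge Z^{39}$. For a comparison kernel it is at most $P^{-1/2+o(1)}$.

\emph{The remaining form.} What is left of \eqref{eq:form} is
\[
\sigma_m\,\EE\,\one_{(a,b)=1}\sum_hK(\ba,\bb,h)e(\theta dh)\,\EE_NF_{da}(N)G_{db}(N+dh).
\]
Given one of $\ba$ and $\bb$, the event $(a,b)>1$ has probability $O(j^2/P)$. By Cauchy--Schwarz, we may drop $\one_{(a,b)=1}$ at a cost of $O(\kappa_1j^2P^{-1}\|F\|\|G\|)$.

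Expand $F_A(N)=\sum_{\xi\bmod Q}\phi_\xi(A)e(-\xi N/Q)$ and $G_A(N)=\sum_{\xi\bmod Q}\psi_\xi(A)e(\xi N/Q)$. View $\phi_\xi$ and $\psi_\xi$ as symmetric functions on $\Pa^m$. The form becomes $\sigma_m\sum_\xi\mathcal M_K(\phi_\xi,\psi_\xi;\theta+\xi/Q)$. By Parseval's identity, $\sigma_m\sum_\xi\|\phi_\xi\|^2=\|F\|^2$, and likewise for $G$. Now combine the kernels and apply Lemma \ref{lem:ideal} for each $\xi$.
\end{proof}

\subsection{Passing to the integers}
\begin{proposition}\label{prop:trace}
Let $\eta=Z^{-18.4}$. Let $G\colon\ZZ\to\mathbb C$ be supported on $[1,XL]$, with $|G|\le1$ and $\sum|G(N)|^2\le\sigma_mX$. Then $\|TG\|_{\ell^2(\ZZ)}^2\le2\eta^2\sigma_mX$.
\end{proposition}
\begin{proof}
Put $r=B^5$ and $R=B^{10}$. A \emph{pattern of length $n$} is a function $N\mapsto\prod_{l=1}^n\one_{(N+t_l,Q)=A_l}$. It factors as $\prod_{p\in\Pa}\phi_p(N)$. Here each $\phi_p$ is the indicator either of at most one class modulo $p$, or of the complement of at most $n$ classes. We need two properties of patterns of length $n\le5r$.

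First, expand the pattern in the orthogonal decomposition of Efron and Stein \cite{ES}, by writing each $\phi_p$ as its mean plus a function of mean zero. Since $\phi_p$ has variance at most $n/p$, the components $\phi^{S}$, for $S\subseteq\Pa$, satisfy
\begin{equation}\label{eq:tail}
\sum_{|S|>R}|S|\,\|\phi^{S}\|^2\le\sum_{i>R}\frac{i(n\lambda)^i}{i!}\le e^{-R}.
\end{equation}
This remains true if some of the factors $\phi_p$ are omitted.

Second, the average of the pattern over the integers in $[1,XL]$ is within $O(e^{-R})$ of its mean on $\ZZ/Q\ZZ$. To see this, apply the Bonferroni inequalities of orders $R-1$ and $R$ to the factors of the second kind. The means of the two bounding functions differ by at most $(n\lambda)^R/R!\le e^{-R}$. Each is a signed sum of at most $(2nz)^R\le x^{1/4}$ indicators of residue classes, so its average is within $O(x^{-1/4})$ of its mean.

Fix $\theta$. Let $G_0\in\mathcal H$ be the indicator of the $N$ with $(N,Q)$ good. Obtain $G_1,\dots,G_{2r}$ by applying $T_\theta$ and $T_\theta^*$ alternately. Each $G_i$ is a linear combination of patterns of length $i+1$, and the absolute values of the coefficients sum to at most $L^{2i+1}$. For any function $\phi$ we have $\sum_q\|\Df_q\phi\|^2=\sum_S|S|\|\phi^S\|^2$. Since $r\log L\ll B^9$, \eqref{eq:tail} and the triangle inequality give
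\[
\mathcal I(G_i)\le R\|G_i\|^2+L^{10r}e^{-R}\le R\|G_i\|^2+e^{-R/2}.
\]
If $\|G_i\|<e^{-R/4}$ for some $i$, then $\|G_{2r}\|\le W^{18r}e^{-R/4}\le\eta^{2r}$. Otherwise $\mathcal I(G_i)\le(R+1)\|G_i\|^2$ for all $i$. As $R=Z^{o(1)}$, Proposition \ref{prop:transfer} applied to $G_i$ and $\overline{G_{i+1}}$, or to their conjugates in the adjoint steps, gives $\|G_{i+1}\|\le\eta\|G_i\|$. In both cases $\|G_{2r}\|\le\eta^{2r}$.

Let $S=T^*T$, acting on $\ell^2(\ZZ)$. Then $G_{2r}(N)=\sum_tS^r(N,N+t)e(\theta t)$. Integrating over $\theta\in[0,1]$, we see that
\[
S^{2r}(N,N)=\sum_{N'}|S^r(N,N')|^2
\]
has mean at most $\eta^{4r}$ on $\ZZ/Q\ZZ$. This function is a linear combination of patterns of length $4r+1$, with coefficients of total size at most $L^{9r}$. By the second property, its average over $[1,XL]$ is at most $2\eta^{4r}$. Each row of $S^r$ has at most $4rL+1$ nonzero entries, so Cauchy--Schwarz gives
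\[
\langle G,S^rG\rangle\le\sum_{1\le N\le XL}\sum_{N'}|S^r(N,N')|\le XL^2\eta^{2r}.
\]
Finally, $S$ is positive semidefinite, and H\"older's inequality gives
\[
\|TG\|^2=\langle G,SG\rangle\le\|G\|^{2-2/r}\langle G,S^rG\rangle^{1/r}\le\eta^2\sigma_mX(L^2/\sigma_m)^{1/r}\le2\eta^2\sigma_mX.\qedhere
\]
\end{proof}

\subsection{Short intervals}\label{sec:short}
The hypotheses on $f_1$ and $f_2$ enter only through the next lemma.

\begin{lem}\label{lem:short}
Let $2\le n_0\le m$ and $f^*(n)=\sum_{av=n}\pi_{n_0}(a)\sqrt a\,f(v)$. If $P^{7/4}\le H'\le L$ and $\beta\in\mathcal F$, then
\[
\int_\RR\bigg|\frac1{H'}\sum_{t<n\le t+H'}f^*(n)e(\beta n)\bigg|^2dt\le XW^{-12}.
\]
\end{lem}
\begin{proof}
Write $n=pa_1v_1v_2$, with weight $\pi_1(p)\pi_{n_0-1}(a_1)\sqrt{pa_1}f_1(v_1)f_2(v_2)$. Restrict each of the four variables to a dyadic range, at scales $P_1,A_1,X_1,X_2$, and to a class modulo the denominator of $\beta$. There are at most $W^9$ nonzero pieces. On each of them $e(\beta n)$ is constant, $X_1X_2\le X$, and $Y:=P_1A_1X_1X_2\le x^3$. By fact (a), the integral for one piece is
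\[
\ll X\int_\RR|D_0D_1D_2D_3|^2\min\Big\{1,\frac Y{H'|\tau|}\Big\}^2d\tau,
\]
where, with the variables restricted as above,
\[
D_0=\sum\pi_1(p)\Big(\frac{P_1}p\Big)^{1/2}p^{-i\tau},\qquad
D_3=\sum\pi_{n_0-1}(a_1)\Big(\frac{A_1}{a_1}\Big)^{1/2}a_1^{-i\tau},\qquad
D_l=\sum\frac{f_l(v_l)}{v_l^{1+i\tau}}\quad(l=1,2).
\]
We have $|D_0|,|D_3|\le1$. The coefficients of $D_1D_2D_3$ are supported on $n\asymp Y/P_1$ and are at most $W/n$ in absolute value. Since $P_1\le H'$, the mean value theorem in (a) shows that the set where $|D_0|\le W^{-20}$ contributes $O(XW^{-38})$. It also shows that the range $|\tau|>Y$ contributes $O(XW^2/H')$.

By (b), the remaining $\tau$ lie in $x^{o(1)}$ unit intervals. On these we use $|D_1|\le W^{-20}$, and apply (c) to $D_2$. They contribute $O(XW^{-40}\LL)$. The lemma follows from the triangle inequality in $L^2$.
\end{proof}

\subsection{Conclusion}
For good $A$, and $v$ coprime to $Q$, put $F(Av)=f(v)/\sqrt A$ and $G(Av)=g(v)/\sqrt A$. Let $F$ and $G$ vanish at all other integers. Both satisfy the hypotheses of Proposition \ref{prop:trace}, so
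\begin{equation}\label{eq:pairing}
\bigg|\sum_{N,N'}F(N)T(N,N')G(N')\bigg|\le2\eta\sigma_mX.
\end{equation}
If $N=dav$ and $N'=dbw$, then $N'=N+dh$ means that $bw-av=h$. Hence $T_K$ contributes to the sum in \eqref{eq:pairing} the amount
\[
\sigma_m\,\EE\,\one_{\mathcal E}\sqrt{ab}\sum_{v,w}K(\ba,\bb,bw-av)f(v)g(w).
\]
Here $\mathcal E$ is the event that $da$ and $db$ are good and $(a,b)=1$. By Lemma \ref{lem:good}, it fails with probability $O(P^{-1/3})$. Let $\mathcal C_K$ be the same expectation without $\one_{\mathcal E}$. Then $\mathcal C_{K_0}$ is the sum in \eqref{eq:main}.

With $\delta=(a,b)$, we have
\begin{equation}\label{eq:count}
\sqrt{ab}\;\#\{v,w\le X:bw-av=h\}\le2X\delta\,\one_{\delta\mid h}.
\end{equation}
For $K_0$, the condition $\delta\mid k$ forces $\delta=1$, so dropping $\one_{\mathcal E}$ costs $O(XP^{-1/3})$. For a comparison kernel, the quantity being averaged is $O(XW^4(1+\delta/H_0))$. Summing over the ways of matching equal entries of $\ba$ and $\bb$ gives $\EE\delta\le(1+j/\lambda)^j\le W$. So the cost is $O(XW^4P^{-1/3})$. It remains to show that $\mathcal C_K\ll XW^{-3/2}$ for every comparison kernel $K$.

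Fix $a'\sim H_1$ and $b'\sim H_2$. Define $f^*$ as in Lemma \ref{lem:short} with $n_0=j-s$, and define $g^*$ similarly with $n_0=j-s'$. The conditional expectation is
\[
\sqrt{a'b'}\sum_{n,n'}f^*(n)g^*(n')\varpi(b'n'-a'n-ka'b').
\]
By Fourier inversion, its absolute value is at most
\[
\sqrt{a'b'}\sum_{\beta\in\mathcal F}\int_0^1\Phi(\alpha-\beta)\bigg|\sum_nf^*(n)e(a'n\alpha)\bigg|\bigg|\sum_{n'}g^*(n')e(-b'n'\alpha)\bigg|\,d\alpha.
\]
Put $H'=H_0/a'$, so that $H'\ge H_2/(4W^2)\ge P^{7/4}$. Expanding the squares on both sides shows that
\[
a'\int_0^1\Phi(\alpha-\beta)\bigg|\sum_nf^*(n)e(a'n\alpha)\bigg|^2d\alpha=\int_\RR\bigg|\frac1{H'}\sum_{t<n\le t+H'}f^*(n)e(a'\beta n)\bigg|^2dt.
\]
This is at most $XW^{-12}$ by Lemma \ref{lem:short}. The corresponding integral for $g^*$ is at most $2\sum|g^*(n)|^2\le2WX$. By Cauchy--Schwarz, $\mathcal C_K\ll W^4\cdot XW^{-11/2}$, as required. Together with \eqref{eq:pairing}, this proves Theorem \ref{thm:main}. \qed

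\section{Type I and Type II sums}
\subsection{A weight on smooth numbers}
Let $u_1=\lceil2u\rceil$ and $Y_i=\exp(2^i)$. Define $i_0$ and $i_1$ by $Z\le Y_{i_0}<Z^2$ and $Y_{i_1}\le x^{1/u_1}<Y_{i_1}^2$. Our list of \emph{scales} consists of $Y_{i_0},\dots,Y_{i_1}$ and $u_1$ copies of a number $y_0$. There are $t=O(u)$ scales. Let $V$ be their product.

Choose $A_0\le z^J$ with $\sum_{a\sim A_0}\pi_J(a)\gg1/\LL$, and then choose $y_0$ so that $V=x/(2^{t+4}A_0)$. Thus $x^{1-o(1)}\le y_0^{u_1}\le x$.

Let $\nu(v)$ be the number of ways of writing $v$ as a product of one prime $p\sim Y$ for each scale $Y$. None of these primes lies in $\Pa$, because $P=2Y_i$ for some $i$ and $Y_{i+1}=P^2/4>z$. By \eqref{eq:sizes}, $\nu(v)\le Z^{o(1)}$ and $\sum_v\nu(v)=VZ^{o(1)}$.

The subproducts of the $Y_i$ are all the powers of $Y_{i_0}$ below $Y_{i_1}^2$, and $y_0<Y_{i_1}^2$. Therefore
\begin{equation}\label{eq:factor}
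\text{for each $E\in[x^{1/20},x^{9/10}]$, some subproduct of the scales lies in $[EZ^{-2},E]$.}
\end{equation}
Let $\epsilon=2$ if $\ell$ is odd and $\epsilon=1$ otherwise, and put
\[
F(N)=\sum_{N=\epsilon av}\pi_J(a)\nu(v).
\]
If $F(n+\ell)\ne0$, then $n+\ell$ is $y$-smooth and $(n,2\ell)=1$.

Fix a smooth function $\omega\colon\RR\to[0,1]$, supported on $[1/2,3]$ and equal to $1$ on $[1,2]$. The terms of $F$ with $a\sim A_0$ lie in $(2^{-t-4}x,x/4]$. So there is $x_1\in[2^{-t-5}x,x/4]$ for which $\Theta(n):=\omega(n/x_1)F(n+\ell)$ satisfies
\begin{equation}\label{eq:mass}
\sum_n\Theta(n)\ge VZ^{-o(1)},\qquad\max_n\Theta(n)\le Z^{1+o(1)}V/x.
\end{equation}
The second bound follows from $\pi_J(a)\le Z^{1+o(1)}/a$.

\subsection{Type I sums}
\begin{lem}\label{lem:I}
With $I$ running over the subintervals of $[1,x]$, we have
\[
\sum_{d\le x^{1/4}}\rho(d)\max_I\bigg|\sum_{n\in I,\ d\mid n}\rho(n)F(n+\ell)-\frac{\VV_\ell}d\sum_{n\in I}F(n+\ell)\bigg|\le VZ^{-1+o(1)}.
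\]
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:bv}
\sum_{d\le x^{1/3}}\max_I\bigg|\sum_{n\in I,\ d\mid n}F(n+\ell)-g_\ell(d)\sum_{n\in I}F(n+\ell)\bigg|\le VZ^{-1+o(1)}.
\end{equation}
Both inner terms vanish unless $(d,2\ell)=1$. In that case, detect $N=n+\ell\equiv\ell\bmod d$ with characters.

The principal character gives the main term with the extra condition $(N,d)=1$. Each $N$ has at most $t+J$ odd prime factors, all exceeding $Z$. So removing the condition costs $VZ^{-1+o(1)}$ in total.

Any other character has the form $\chi(N)\one_{(N,d')=1}$, where $d=qd'$ and $\chi$ is primitive modulo $q>1$. We use $\varphi(d)\ge\varphi(q)\varphi(d')$. If $q\le W$, fix all the variables in $F$ except one prime $p\sim y_0$, and apply Lemma \ref{lem:pnt}. These characters contribute $O(VW^2e^{-\LL^{1/5}})$.

For the other characters, restrict to $q\sim R$ and $a\sim A$. By \eqref{eq:factor}, $F$ is then a convolution of two sequences, each of length $x^{1/2+o(1)}$. The product of their lengths is $AVZ^{o(1)}$, and the product of their maxima is at most $Z^{1+o(1)}/A$. By fact (e), the contribution is at most $VZ^{1+o(1)}(R^{-1}+x^{-1/7})$. As $R\gg W$, this proves \eqref{eq:bv}.

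For each rough $d\le x^{1/4}$, apply fact (f) to $a_n=F(n+\ell)\one_{n\in I,\,d\mid n}$. The product $d\delta$ determines $d$ and $\delta$, so \eqref{eq:bv} bounds the sum of all the remainders. Finally, $g_\ell(d)=(1+O(\LL/z))/d$.
\end{proof}

\subsection{Type II sums}
\begin{proposition}\label{prop:II}
Let $x^{1/10}\le M\le x^{9/10}$ and $|\alpha|,|\beta|\le1$. Suppose that $\alpha$ is supported on rough integers $m\sim M$ and is $W^{25}$-uniform. Then
\[
\sum_{m,n}\alpha(m)\beta(n)\Theta(mn)\ll VZ^{-1}.
\]
\end{proposition}
\begin{proof}
We may assume that $\beta$ is supported on $n\le x$. Remove the factor $\omega(mn/x_1)$ by Mellin inversion. By partial summation, $\alpha(m)m^{i\tau}/(1+|\tau|)$ is $W^{24}$-uniform. So it suffices to bound $\sum\alpha(m)\beta(n)F(mn+\ell)$ when $\alpha$ is $W^{24}$-uniform.

By \eqref{eq:factor}, some subproduct $D_0$ of the scales lies in $[MZ^{-6},MZ^{-4}]$. Put $H=V/D_0\ge x^{1/20}$, and factor accordingly:
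\[
F=\nu_1*F_2,\qquad F_2=\pi_J*\nu_2.
\]
Here $\nu_1$ includes the factor $\epsilon$ and is supported on integers in $[D_0,2^{t+1}D_0]$ coprime to $\ell$. The function $\nu_2$ is supported on $[H,2^tH]$. Both are at most $Z^{o(1)}$.

Write $mn+\ell=dh$, with weight $\nu_1(d)F_2(h)$, and let $\Sigma_D$ be the part of the sum with $d\sim D$. Put $\Delta=M/D$, so that $Z^{4-o(1)}\le\Delta\le2Z^6$. By the Cauchy--Schwarz inequality,
\[
|\Sigma_D|^2\le D^2Z^{o(1)}\Sigma',\qquad
\Sigma':=\sum_{(d,\ell)=1}\omega(d/D)\sum_{n\ge1}\frac nd\bigg|\sum_{dh-mn=\ell}\alpha(m)F_2(h)\bigg|^2.
\]
Since $DH=VZ^{o(1)}$, it is enough to prove that $\Sigma'\le H^2Z^{-3+o(1)}$.

Expand the square, with variables $(m,h)$ and $(m',h')$. As $(d,n)=1$, we have $m'=m+kd$ and $h'=h+kn$ for an integer $k$ with $|k|\le2\Delta$.

\emph{The terms with $k=0$.} Here $n/d\ll h/M$ and $hF_2(h)\le HZ^{1+o(1)}$. For fixed $h$, the number of triples $(d,m,n)$ is at most the sum over $d\le3D$ of the number of divisors of $dh-\ell$. By Shiu's bound for the divisor function in progressions \cite{Shiu}, this is $O(D\LL^2)$. Since $\sum_hF_2(h)\le HZ^{o(1)}$, these terms contribute at most $H^2Z^{1+o(1)}/\Delta\le H^2Z^{-3+o(1)}$.

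\emph{The terms with $k\ne0$.} These satisfy
\begin{equation}\label{eq:det}
m'h-mh'=k\ell,\qquad d=(m'-m)/k.
\end{equation}
Conversely, suppose that \eqref{eq:det} holds with $d$ an integer in $[D/2,3D]$. Then $m\mid k(dh-\ell)$, and $(m,k)=1$ because $m$ is rough. So $n=(dh-\ell)/m$ is a positive integer, $h'=h+kn$, and $dh'-m'n=\ell$. We may therefore sum over the solutions of \eqref{eq:det}. For these,
\[
\frac nd=\bigg(\frac{(dh-\ell)(dh'-\ell)}{d^2mm'}\bigg)^{1/2}=\Big(\frac{hh'}{mm'}\Big)^{1/2}(1+O(1/V)).
\]
By \eqref{eq:count}, the error term contributes at most $H^2Z^{O(1)}/V$.

Fix $k$. The conditions $k\mid m'-m$ and $((m'-m)/k,\ell)=1$ restrict $(m,m')$ to $O(|k|)$ pairs of classes modulo $k\ell$. Fix such a pair. Write
\[
\omega\Big(\frac{m'-m}{kD}\Big)=\int_\RR\widehat\omega(\xi)\,e\Big(\frac{\xi m'}{kD}\Big)e\Big(-\frac{\xi m}{kD}\Big)\,d\xi,
\]
and write $h=bh_0$ and $h'=ah_0'$, where $a$ and $b$ carry the weight $\pi_J$. For fixed $\xi$ we obtain
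\[
\frac HM\sum_{a,b}\pi_J(a)\pi_J(b)\sqrt{ab}\sum_{bw-av=k\ell}(f_1*f_2)(v)\,(g_1*f_2)(w).
\]
Here $f_2(h_0)=\nu_2(h_0)\sqrt{h_0/H}$. The function $f_1$ is the restriction of $\alpha(m)\sqrt{M/m}\,e(-\xi m/(kD))$ to a class modulo $k\ell$, and $g_1$ is defined similarly from $\overline\alpha$.

Both convolutions are supported on integers coprime to $Q$ up to $X=2^{t+1}MH$. An integer $v\le x^2$ has $O(\LL)$ prime factors, so $\sum_{h_0\mid v}\nu_2(h_0)\le O(\LL)^t=Z^{o(1)}$. By partial summation, $f_1/(1+|\xi|)$ is $W^{20}$-uniform. After dividing by $(1+|\xi|)Z^{o(1)}$ we may apply Theorem \ref{thm:main}, which bounds the last display by $(1+|\xi|)H^2Z^{-18+o(1)}$.

Integrate against $|\widehat\omega(\xi)|$, and sum over the $O(\Delta^2)$ choices of $k$ and the classes. The terms with $k\neq0$ contribute at most $H^2Z^{-6+o(1)}$.
\end{proof}

\section{Proofs of the applications}
We show below that, for every admissible choice of $J$,
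\begin{equation}\label{eq:goal}
\pi_\ell(x,y)\ge xZ^{-1-o(1)},\qquad\Psi_\ell(x,y)\ge xZ^{-1-o(1)}.
\end{equation}
This suffices for Theorems \ref{thm:primes} and \ref{thm:pairs}. Indeed, suppose that one of the counts is below $xu^{-C(x)u}$ along a sequence of $x$ on which $C(x)\to\infty$. Taking $J=\lceil u\min\{C(x),\log u\}^{1/2}\rceil$ then contradicts \eqref{eq:goal}.

\subsection{Proof of Theorem \ref{thm:primes}}
Let $U=x^{1/9}$. For $n>U$, Vaughan's identity reads
\[
\Lambda(n)=\sum_{\substack{d\mid n\\d\le U}}\mu(d)\log\frac nd-\sum_{\substack{d_1d_2\mid n\\d_1,d_2\le U}}\mu(d_1)\Lambda(d_2)+\sum_{\substack{mn'=n\\m>U}}\mu(m)\sum_{\substack{d\mid n'\\d>U}}\Lambda(d).
\]
Multiply by $\rho(n)\Theta(n)$ and sum over $n$. All the variables are then rough.

In the third term, $U<m\le x^{8/9}$. On each dyadic range, $\mu\rho$ is $W^{25}$-uniform by Lemma \ref{lem:pnt} and orthogonality of characters, since rough numbers are coprime to all the moduli involved. By Proposition \ref{prop:II}, this term contributes at most $VZ^{-1+o(1)}$.

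By Lemma \ref{lem:I} and partial summation, the first two terms contribute
\[
\VV_\ell\sum_n\Theta(n)\bigg(\sum_{d\le U}\frac{\mu(d)\rho(d)}d\log\frac nd-\sum_{d_1\le U}\frac{\mu(d_1)\rho(d_1)}{d_1}\sum_{d_2\le U}\frac{\Lambda(d_2)\rho(d_2)}{d_2}\bigg)+O(VZ^{-1+o(1)}).
\]
By \eqref{eq:musums}, the bracket is $1/\VV+o(1)$. Hence \eqref{eq:mass} gives
\[
\sum_n\Lambda(n)\rho(n)\Theta(n)=(1+o(1))\frac{\VV_\ell}{\VV}\sum_n\Theta(n)\ge VZ^{-o(1)}.
\]
By the second bound in \eqref{eq:mass}, higher prime powers are negligible, and at least $xZ^{-1-o(1)}$ primes $p\le x$ have $\Theta(p)\ne0$. For each of them $p+\ell$ is $y$-smooth. \qed

\subsection{Proof of Theorem \ref{thm:pairs}}
Let $y_1=x_1^{1/u_1}$ and $j=\lfloor u_1/5\rfloor$. Let $\beta(d)$ count the representations of $d$ as an ordered product of $j$ primes $p\sim y_1$. Let $\gamma$ be the same function for $u_1-j-1$ primes, scaled so that $\sum_n\gamma(n)/n=1$. Then $\beta,\gamma\le Z^{o(1)}$ and $\sum_d\beta(d)/d\ge Z^{-o(1)}$. Put $\alpha=\gamma*\Lambda_0$.

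If $\beta(d)\Theta(md)\ne0$, then $d\le x^{1/4}$ is rough, and $m$ lies in one of $O(u)$ dyadic ranges $m\sim M$, with $M=x^{4/5+o(1)}$. In these ranges, the prime in the factor $\Lambda_0$ of $\alpha$ lies in $[2^{-u_1-1}y_1,6y_1]$. So there $\alpha\le Z^{o(1)}$, and $\alpha$ is supported on integers that are both rough and $y$-smooth.

Apply Lemma \ref{lem:pnt} to that prime. For an interval $I\subseteq(M,2M]$, a character $\chi$ modulo $q\le W^{25}$, and $|\tau|\le x^3$, it gives
\[
\sum_{m\in I}\alpha(m)\chi(m)m^{-1-i\tau}=\one_{\chi=\chi_0}\int_Iv^{-1-i\tau}\,dv+O(e^{-\LL^{1/5}}).
\]
The same formula holds for $\rho/\VV$. Hence $\alpha-\rho/\VV$ is $W^{25}$-uniform on each of the dyadic ranges. Proposition \ref{prop:II} and then Lemma \ref{lem:I} give
\begin{align*}
\sum_n(\alpha*\beta)(n)\Theta(n)&=\frac1\VV\sum_d\beta(d)\sum_m\rho(m)\Theta(md)+O(VZ^{-1+o(1)})\\
&=\frac{\VV_\ell}{\VV}\sum_d\frac{\beta(d)}d\sum_n\Theta(n)+O(VZ^{-1+o(1)})\ \ge\ VZ^{-o(1)}.
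\end{align*}
Each summand on the left is at most $Z^{1+o(1)}V/x$. It vanishes unless $n\le x$ and both $n$ and $n+\ell$ are $y$-smooth. This proves the second half of \eqref{eq:goal}. \qed

\subsection{Proof of Corollary \ref{cor:totient}}
We follow the argument of Erd\H{o}s \cite{Erd35}. Take $\ell=-1$, $c=10^{-3}$, $k=\lfloor y\rfloor$ and $N=x^k$. Since $u^{Cu}\le y$, Theorem \ref{thm:primes} provides at least
\[
\binom{\pi_{-1}(x,y)}{k}\ge(x/y^2)^k
\]
products of $k$ distinct primes whose totients are $y$-smooth and at most $N$. The number of $y$-smooth integers up to $N$ is at most $(1+2\log N)^{\pi(y)}=e^{O(y)}\le y^k$. So some $n\le N$ has at least $(x/y^3)^k=N^{1-3/u}$ preimages under $\varphi$.

Now $\log\log N\le2\log y=2u^{(1-c)/c}$, and hence $3/u\le(\log\log N)^{-c}$ for large $x$. The number of preimages tends to infinity with $x$, so $n$ does too. Since $v^{1-(\log\log v)^{-c}}$ is increasing for large $v$, the corollary follows. \qed

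\end{document}
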